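# Approximate Matchings in Logarithmic Space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that maximum matching can be approximated arbitrarily well in **deterministic logarithmic space** on general graphs. For every fixed $\varepsilon>0$:

* We compute a $(1-\varepsilon)$-approximate maximum weight matching with $O(\log n)$ bits of work space. Logspace approximation schemes for matching were known only for sparse classes, such as planar and bounded-degree graphs.
* We compute a $(2+\varepsilon)$-approximate minimum weight vertex cover in the same space. The previous logspace algorithm for general graphs had a polynomial approximation ratio.

The algorithm adapts the sampling strategy of Assadi, Behnezhad, Konrad, Naidu, and Sundaresan for dynamic streams. Their $O(\log\log n)$ batches become the terms of a geometric series that bounds the size of a recursion stack.

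## 1 Introduction

A **logspace** algorithm has a read-only input, a write-only output, and $O(\log n)$ bits of work space. It can hold the names of only constantly many vertices, so even greedy matching, which remembers the matched vertices, is unavailable. Approximation in this model was studied systematically by Tantau [Tan07]. For matchings and vertex covers, the following is known.

* Exact matching is NL-hard [CSV84]. It can be solved with the help of an additional catalytic memory of polynomial size [AM25, CDK+26].
* Luby's algorithm [Lub86] gives a maximal matching, and so a 2-approximation for both problems, in $O(\log^2 n)$ space (see [BRS20]). The same space suffices to estimate the matching size from random edge samples [KMNT20].
* Datta, Kulkarni, and Mukherjee [DKM16] gave a logspace approximation scheme for matching in bounded-degree graphs, planar graphs, and some other sparse classes.
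* Biswas, Raman, and Saurabh [BRS20] gave a logspace 2-approximation for vertex cover in bounded-degree graphs. In general graphs they obtain ratio $O(n^\delta/\delta)$ in space $O(\delta^{-1}\log n)$.

To our knowledge, this leaves the basic question open:

> *Can maximum matching or minimum vertex cover be approximated to any constant factor in logspace on general graphs?*

We answer it affirmatively.

### 1.1 Our Contributions

Weights below are positive integers written in binary.

> **Result 1.** For every fixed $\varepsilon>0$, a deterministic logspace algorithm finds a matching of weight at least $1-\varepsilon$ times the maximum in any edge-weighted graph.

One cannot take $\varepsilon=0$ unless $\mathsf L=\mathsf{NL}$. The main step is a constant-factor algorithm for unweighted graphs, which also yields our second result.

> **Result 2.** For every fixed $\varepsilon>0$, a deterministic logspace algorithm finds a vertex cover of weight at most $2+\varepsilon$ times the minimum in any vertex-weighted graph.

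Under the Unique Games Conjecture, no constant below 2 is achievable even in polynomial time [KR08].

**Remark.** A recent preprint [Ope26] claims that $\mathsf L=\mathsf{BPL}$. We do not use it. Nor does it directly imply these results: we know of no earlier randomized logspace algorithm for them, and sampling algorithms for matching reread their random bits.

### 1.2 Our Techniques

Our starting point is the streaming algorithm of [ABK+25]. It describes a large fractional matching by one label per vertex, and it samples edges with computable proxy probabilities that dominate their fractional values. Following [ACG+15], it works in batches, each of which takes the square root of the remaining degree. We keep these three features, but replace its greedy independent set with a smoother process.

We combine them with several other known ideas:

* Our process is a Sinkhorn-type scaling (compare [AZM18]), accelerated as in the $O(\log n/\log\log n)$-round distributed algorithm of [BCGS17].
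* Simulating a local algorithm on a sampled subgraph appears in [GU19, KMNT20].
* Moving through an implicit graph by rotation maps is the method of [Rei08].
* Reusing a seed by making results nearly independent of it, with the help of random shifts, is due to [SZ99].
* Our hash family is a variant of the one in [CRSW13].

## 2 Technical Overview

This section is informal, and the proofs do not rely on it.

Each vertex keeps a potential $a_u$, and the edge $uv$ has weight $a_ua_v$. Potentials grow, except that a vertex slows down to keep its total weight at most 1. One update can be estimated from polylogarithmically many edges, sampled in proportion to their weights.

**Challenge 1: Returning from a recursive call.** To update $u$, we must visit sampled neighbors and compute their earlier potentials. Saving the name of $u$ would cost $\log n$ bits per level of recursion.

Weights grow slowly, so the weights of $d$ steps ago are a proxy for the present ones. They confine the sample to a graph of degree $(\log n)^{O(d)}$. We use these graphs for $d=1,2,4,\ldots$, which is the batch schedule of [ABK+25] read backwards. A call that goes $d$ steps into the past saves only port numbers in these graphs, which take $O(d\log\log n)$ bits. These costs telescope along the stack.

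**Challenge 2: The number of steps.** We can therefore afford $O(\log n/\log\log n)$ steps. Potentials must grow by a polylogarithmic factor per step, and vertices that have collected enough weight must withdraw. Withdrawal amplifies errors. We therefore change growth rates only between *epochs*, of which there are about $\log^{0.03}n$.

**Challenge 3: One seed for all epochs.** A seed is useful only if the weights being sampled do not depend on it, and we cannot store one seed per epoch. Instead, we average $2^{O(\sqrt{\log n})}$ noisy runs of each epoch. The average is very close to the *expected* outcome, which involves no seed. The noisy update is exactly monotone, and this makes the expected outcome a Lipschitz function of the input. The small remaining dependence on the seed then stays small through all epochs.

## 3 Preliminaries

**Notation.** Logarithms are base 2, and $\mu(G)$ is the maximum matching size. Given edge weights, the *load* of a vertex is the total weight of its edges. We write $|x|$ for the sum of the entries of $x$. A composition of constantly many logspace algorithms is again logspace.

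**Parameters.** Assume that $n$ exceeds a large constant. Let $L$ be the least power of two with $2^L\ge 2n$, and let $K$ be the power of two in $[L^{0.01},2L^{0.01})$. Set
$$J=K^3,\qquad \tau=2\Big\lceil\frac{10L}{J\log K}\Big\rceil,\qquad T=\frac{J\tau}2,\qquad D=L^4,\qquad m=L^9,\qquad Q=\lceil L^{0.99}\rceil .$$
Then $10L\le T\log K\le 11L$, $\ \tau<L$, and $\sqrt L\le\tau\log L=O(L/J)=O(L^{0.97})$.

### 3.1 Pseudorandomness Toolkit

Below, $C$ is any constant. All generators are computable in space $O(L)$.

**Proposition 3.1** ([NN93]). For $\beta\ge2^{-CL}$, a seed of $O(\log L+\log(1/\beta))$ bits generates $2^{CL}$ bits such that the parity of any nonempty set of at most $L^3$ of them has bias at most $\beta$.

**Proposition 3.2** (expander walks [IZ89]). For some odd $R=O(L)$, a seed of $O(L)$ bits generates $\omega_1,\ldots,\omega_R\in\{0,1\}^{CL}$ with the following property. For every set of density at most $1/10$, a majority of the $\omega_k$ lie outside the set, except with probability $2^{-3L}$.

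**Proposition 3.3** ([NZ96]). A seed of $O(L)$ bits generates $L$ blocks of $CL$ bits that fool, with error $2^{-Q}$, every non-uniform program that reads the blocks once, in order, and keeps at most $CL$ bits between blocks.

We also use a standard moment bound [BR94]. If $X$ is a sum of independent indicators with mean at most $\nu$, and $k\ge4$ is even, then
$$\mathbb E(X-\mathbb EX)^k\le\big(O(k(\nu+k))\big)^{k/2}.\tag{1}$$
Finally, iterated integer multiplication is in logspace [HAB02]. Hence we can compare a rational exactly with $2^{q/D}$, for an integer $q$, by raising both to the power $D$.

## 4 The Constant-Factor Algorithm

**Theorem 1.** There are a constant $c$ and a deterministic logspace algorithm that, given any graph $G$, outputs a matching $M$ and a vertex cover $U$ with $|U|\le c|M|$.

Until Section 4.5 we work in the bipartite double cover of $G$. It has a left and a right copy of each vertex, and two copies of each edge.

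### 4.1 A Scaling Algorithm for Fractional Matching

A **state** $s$ assigns two reals $(\theta_u,A_u)$ to each vertex. It defines potentials $a_u=2^{\theta_u}$, weights $x_{uv}=a_ua_v$, and loads $\ell(u)$. Distances between states are in the sup norm. Define the growth rate
$$\rho(A)=K^{\max\{-2,\ \min\{1,\ 4-3A\}\}}.$$

> **Algorithm 1** (one exact epoch, from a state $s$).
>
> 1. Fix $\rho_u=\rho(A_u)$ for every $u$.
> 2. For $t=1,\ldots,\tau$, the left side is *active* if $t$ is odd, and the right side otherwise. Each active $u$ computes $\phi=\min\{\rho_u,1/\ell(u)\}$, multiplies $a_u$ by $\phi$, and adds $1/(T\phi)$ to $A_u$.
> 3. Return the resulting state $F(s)$.

Let $s_0$ have $\theta_u=-L$ and $A_u=0$ for all $u$. A sequence $s_0,s_1,\ldots$ with at most $J+1$ terms is an **orbit** if $\|s_{g+1}-F(s_g)\|\le1/L$ for each $g$. We write $\theta^{g,t}$ and $x^{g,t}$ for the values after $t$ steps of the epoch started from $s_g$. The **moment** $(g,t)$ has position $g\tau+t$.

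One step multiplies an edge weight by at most $K$, and all the perturbations together multiply it by at most $2^{2J/L}\le2$. So if $(g',t')$ precedes $(g,t)$ by $d$ positions, then
$$x_e^{g,t}\le 2K^d\,x_e^{g',t'}.\tag{2}$$

**Lemma 4.1.** In every epoch of an orbit, all loads are at most $2K$, and every factor $\phi$ lies in $[K^{-2},K]$.

*Proof.* By induction, each epoch starts with right loads at most 2 and left loads at most $2K$. A step brings the active loads to at most 1, and multiplies the others by at most $K$. So loads never exceed $2K$, which gives the bound on $\phi$. The epoch ends with right loads at most 1 and left loads at most $K$. The perturbation at most doubles them. ∎

**Lemma 4.2.** For an orbit $s_0,\ldots,s_J$, let $Y_e=\sum_{g<J}\sum_{t=0}^{\tau}x_e^{g,t}$. Every vertex has $Y$-load at most $9T$, and every edge has an endpoint of $Y$-load at least $T/10$.

*Proof.* A vertex $u$ is updated $T$ times. Its $Y$-load consists of its loads just before these updates, its loads just after them, and one further term per epoch. The second part is at most $T$, and the third is at most $2KJ\le T$.

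For the first part, note that an exact epoch raises $A_u$ by at least $1/(KJ)>1/L$ and by at most $K^2/J$. Hence the epochs that start with $A_u<2$ form a prefix. Since $\ell(u)\le1/\phi$, they contribute at most $\sum1/\phi\le3T$.

Afterwards $\rho_u=K^{-2}$. Each update then leaves load at most $2/K$, so the load before the next update is at most $2\cdot2^{2/L}\le3$. These epochs contribute at most $2K+3T\le4T$. The total is at most $9T$.

For the lower bound, there are three cases for a vertex $u$.

* *Some epoch starts with $A_u>1$.* Before the first such epoch, $\rho_u=K$ and $\sum1/\phi\ge T(1-J/L)$. In these updates $1/\phi\le1/K+\ell(u)$. So the loads sum to at least $T/2$.
* *Always $\rho_u=K$, and $\phi<K$ in at least $T/10$ updates.* Each of these updates leaves load exactly 1.
* *Neither holds.* Then $\theta_u^{J-1,\tau}\ge-L+0.9\,T\log K-0.2\,T\log K-1\ge5L$.

By Lemma 4.1, the two endpoints of an edge cannot both be in the third case. ∎

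### 4.2 A Hash Family with Thin Tails

Replace each edge by $m$ parallel **items**. Identify the items with distinct elements of $\mathrm{GF}(2^B)$, where $B=O(L)$. We read a $B$-bit hash value as a binary fraction in $[0,1)$.

**Lemma 4.3.** There is a logspace-computable family of hash functions $h$ on the items, with seed length $O(L)$, such that:

1. The values $h(f)$ are uniform and pairwise independent.
2. Suppose $p_f\ge0$ and $\sum_fp_f\le Z$, where $Z\ge1$. For every item $f_0$, conditioned on any value of $h(f_0)$,
$$\Pr\big[\,|\{f:h(f)<p_f\}|>L^7Z^2\,\big]\le2^{-Q}.$$

*Proof.* Split the bit positions into blocks $i=0,1,\ldots$ of lengths $b_i=2^i\cdot4\log L$, truncating the last block. Block $i$ is preceded by $o_i=b_i-b_0$ positions. Let $k_i$ be the least even integer that is at least $\max\{4,40Q/b_i\}$.

Define $\psi(f)\in\{0,1\}^B$ as follows. Block $i$ of all the values $\psi(f)$ comes from an independent copy of Proposition 3.1, with bias $\beta_i=2^{-(b_i+1)k_i-5Q}$. Set
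$$h(f)=c_0+c_1f+\psi(f)$$
for uniform field elements $c_0,c_1$. The seed length is $O(B)+\sum_iO(b_i+Q)=O(L)$. Part 1 follows by conditioning on $\psi$.

For part 2, the conditional mean of the count is at most $Z+2$. Markov's inequality suffices if $Z\ge2^Q$, so assume $Z<2^Q$. Condition also on $c_1$. For $f\ne f_0$, the value $h(f)$ is now a fixed shift of $\psi(f)+\psi(f_0)$. The blocks remain independent. Within block $i$, every nonempty parity involving at most $k_i$ items has bias at most $\beta_i$.

Put $f\neq f_0$ in class $j$ if $j\in\{0,\ldots,B\}$ is largest with $p_f\le2^{-j}$, and in class 0 if $p_f>1$. Then $h(f)<p_f$ forces the first $j$ bits of $h(f)$ to vanish. Class $j$ splits into at most $3Z$ sets of size at most $2^j$.

We show that in each such set $S$, only $O(L^5)$ items have these bits zero, except with probability $2^{-4Q}$. A union bound over the at most $3Z(B+1)$ sets then proves the lemma.

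The claim is trivial if $j\le b_0$. Otherwise let block $i^*\ge1$ contain position $j$. Let $S_{i^*+1}=S$, and for $i\le i^*$ let $S_i$ consist of the items of $S$ whose bits in positions $o_i+1,\ldots,j$ vanish. Put $\nu_i=2^{i^*-i+o_i}$. We prove $|S_i|\le2\nu_i$ for $i=i^*,\ldots,1$ in turn.

Fix the later blocks, and assume the bound for $i+1$ (or $|S|\le2^j$ if $i=i^*$). If block $i$ were truly random, $X=|S_i|$ would have some mean $\bar X\le\nu_i$. Also $\nu_i\ge\max\{L^4,2^{b_i/2}\}$ and $k_i\le L$. By (1), the $k_i$-th moment of $(X-\bar X)/\nu_i$ would be at most $\nu_i^{-k_i/4}\le2^{-5Q}$.

The function $(X-\bar X)/\nu_i$ has Fourier $\ell_1$-norm at most $2|S_{i+1}|/\nu_i\le2^{b_i+1}$. The bias therefore changes this moment by at most $\beta_i2^{(b_i+1)k_i}=2^{-5Q}$. Hence $X>2\nu_i$ has probability at most $2\cdot2^{-5Q}$. There are $O(\log L)$ blocks, and $2\nu_1=O(L^5)$, which proves the claim. ∎

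### 4.3 The Logspace Implementation of Algorithm 1

A **run seed** $\sigma$ has $O(L)$ bits and three independent parts:

* a uniform multiple $\xi\in[0,1)$ of $2^{-L}$;
* a seed for Proposition 3.3, whose first $\tau$ blocks we call $\pi_\tau,\ldots,\pi_1$, in this order;
* a seed for Proposition 3.2, giving $\omega_1,\ldots,\omega_R$.

Let $h_{t,k}$ be the hash function with seed $\pi_t\oplus\omega_k$. In a run, an integer $z_u$ stands for the potential $2^{z_u/D}$.

> **Algorithm 2** (the **ideal run** on a state $s$ with seed $\sigma$).
>
> 1. Let $\xi_u=\xi$ on the left and $\xi_u=1-\xi$ on the right. Set $z_u^0=\lfloor D\theta_u+\xi_u\rfloor$ and $r_u=\lfloor D\log\rho(A_u)+\xi_u\rfloor$.
> 2. In step $t=1,\ldots,\tau$, inactive vertices keep their values. For an active $u$, let $N_k(z)$ count the items $f$ on edges $uv$ with
> $$h_{t,k}(f)<\tfrac12\,2^{(z+z_v^{t-1})/D}.$$
> Call $z$ *accepted* if $N_k(z)\le m/2$ for a majority of $k$. Let $z_u^t$ be the largest accepted integer in $[z_u^{t-1}-3D\log K,\ z_u^{t-1}+r_u]$, or the lower end if there is none.
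> 3. At each $u$, output the pair
> $$\Big(\frac{z_u^\tau}D,\ \ A_u+\frac1{TD}\sum_{t:\ u\text{ active}}\big\lceil D\cdot2^{(z_u^{t-1}-z_u^t)/D}\big\rceil\Big).$$

Whatever the counts are, a run changes $\theta_u$ by $O(L/J)$ and $A_u$ by at most 2. In particular, both changes are at most $L$.

The ideal run looks at all items. The run that we actually compute looks only at those that pass a sequence of proxy tests.

**Checkpoints.** The checkpoints of step $t$ in epoch $g$ are the following moments, in order and without repetition:

* $(g,t-1),(g,t-2),(g,t-4),\ldots$, while the second coordinate is positive;
* $(g,0)$;
* $(g-1,0),(g-3,0),(g-7,0),\ldots$, while the first coordinate is positive;
* $(0,0)$.

Number them $0,\ldots,I$, so that $I=O(\log L)$. Let checkpoint $i$ precede $(g,t)$ by $d_i$ positions. Thus $d_0=1$.

**The pruned run.** Its input is a seed $\sigma$ and a **history** of states $\hat s_0=s_0,\hat s_1,\ldots,\hat s_g$. The value of a vertex at a checkpoint $(g,t')$ is the run's own $z^{t'}_u$. Its value at $(g',0)$, for $g'<g$, is $\lfloor D\theta_u\rfloor$ with $\theta_u$ taken from $\hat s_{g'}$. Let $\hat x^{(i)}$ be the edge weights given by the values at checkpoint $i$.

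For each $t$ and $k$, let $H_{I+1}$ contain all items. For $i=I,\ldots,0$:

* An item $f\in H_{i+1}$ on an edge $e$ is an **$i$-candidate** if $h_{t,k}(f)<K^{2d_i}\hat x_e^{(i)}$.
* $H_i$ consists of the $i$-candidates whose two endpoints each have at most $L^{30d_i}$ $i$-candidates.

The pruned run is Algorithm 2 on $\hat s_g$, except that $N_k$ counts only items of $H_0$.

**Averaging.** Let $\delta_0=2^{-\lceil\sqrt L\rceil}$. A **master seed** is a seed for Proposition 3.2. We interpret each of its $R$ strings as the seed of a *group* of $\delta_0^{-3}$ pairwise independent uniform run seeds. This is the median-of-averages sampler of [BGG93].

> **Algorithm 3** (the computed states). Set $\hat s_0=s_0$. For $g<J$, perform the pruned run on $\hat s_0,\ldots,\hat s_g$ with every seed of every group. Each coordinate of $\hat s_{g+1}$ is the median, over the groups, of the group's average output.

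**Lemma 4.4.** Given a master seed, every entry of every $\hat s_g$ is computable in space $O(L)$. So is every value $z^t_u$ of a pruned run on these states with a given seed.

*Proof.* We use one vertex register, a stack, and $O(L)$ bits of scratch space that is never live across a recursive call. Entries of states are rationals with $O(\sqrt L)$ bits. The values $z_u^t$ have $O(\log L)$ bits.

The *level* of an item $f$ is the least integer $q$ with $h_{t,k}(f)<2^{q/D}$, or $-\infty$ if the hash value is zero. It has $O(\log L)$ bits, and every hash test above is a comparison with it. Fix an order on the items. The *port* of an $i$-candidate at an endpoint is its rank among the $i$-candidates there.

We use three procedures, each acting on the vertex in the register.

**Rot$_i(p)$.** If port $p$ holds an item of $H_i$, this procedure moves the register to the other endpoint, and returns the item's port there and its level. Otherwise it reports failure and leaves the register unchanged. A second call with the returned port undoes the move.

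Checkpoint $I$ involves only $s_0$, so Rot$_I$ is computed directly in scratch space. For $i<I$, loop over the ports $1,\ldots,L^{30d_{i+1}}$ of $H_{i+1}$. For each port:

1. Obtain the checkpoint value at the current vertex.
2. Cross with Rot$_{i+1}$, skipping the port if this fails.
3. Obtain the checkpoint value there, and cross back.
4. Perform the candidate test.

This counts the $i$-candidates and finds the $p$-th. If it exists and the count is within the limit, cross it and repeat the loop to find the count and the port at the other end. Cross back and fail if that count is too large. The frame has $O(d_{i+1}\log L)$ bits.

**Value$(t)$** returns $z_u^t$. It obtains $z^0_u$ and $r_u$ from State$(g)$, and $z_u^{t-1}$ from Value$(t-1)$. If $u$ is active, it loops over $z$, $k$, and the ports of $H_0$. It crosses each port with Rot$_0$, calls Value$(t-1)$, and crosses back. The frame has $O(\log L)$ bits.

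**State$(g+1)$** returns $\hat s_{g+1}(u)$. It loops over runs, calling Value and State$(g)$. It finds a median by recomputing the group averages and counting those below each candidate. The frame has $O(\sqrt L)$ bits. These include the index of the current run, from which its seed is recomputed in scratch space when needed.

It remains to bound the stack. Consider a stretch Value$(t)$, Rot$_0,\ldots,$ Rot$_i$ that is followed by Value$(t')$ in the same run, with $t'\ge1$. Here $d_j=2^j$ and $d_{j+1}\le2d_j$ for all $j\le i$, and $d_i=t-t'$. The stretch therefore takes $O((t-t')\log L)$ bits. The same bound holds for a direct call to Value$(t-1)$. Within one run, these costs sum to $O(\tau\log L)$.

The last stretch of a run in epoch $g$ leads to State$(g')$ for some $g'\le g$, or ends at Rot$_I$, which we count as $g'=0$. The checkpoint distances inside the epoch sum to $O(\tau)$, and the $q$-th distance beyond it is at most $2^q\tau$. So this stretch takes $O((g-g'+1)\tau\log L)$ bits.

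Since $\sqrt L\le\tau\log L$, the whole passage from State$(g+1)$ to State$(g')$ takes $O((g+1-g')\tau\log L)$ bits. Summing along the stack gives $O(J\tau\log L)=O(L)$. ∎

### 4.4 The Computed States Follow an Orbit

From now on, $s_0,\ldots,s_J$ are the **reference states**, defined by
$$s_{g+1}=\mathbb E_\sigma\big[\text{output of the ideal run on }s_g\big].$$
They do not depend on any seed. A history is **close** if $\|\hat s_i-s_i\|\le L^{-6}$ for all $i\le g$.

For the moment, fix $g<J$ and assume that $s_0,\ldots,s_g$ is an orbit. Corollary 4.8 will remove this assumption.

Fix a step $t$ and a hash function $h$. Let $x^{(i)}$ be the exact weights of the orbit at checkpoint $i$. The following notions depend only on $h$ and the orbit.

* An item $f$ on $e$ is **relevant** if $h(f)<2Kx_e^{g,t-1}$.
* It lies in **envelope $i$** if $h(f)<2K^{2d_i}x_e^{(i)}$.
* A vertex is **crowded** if, for some $i$, more than $L^{30d_i}$ of its items lie in envelope $i$.
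* The function $h$ is **clean** for $(u,t)$ if no relevant item at $u$ has a crowded endpoint.

**Claim 4.5.** A random $h$ is clean for $(u,t)$, except with probability $L^{10}2^{-Q}$.

*Proof.* By Lemma 4.1, the thresholds of envelope $i$ at a vertex sum to at most $Z=4mK^{2d_i+1}$, and $L^7Z^2\le L^{30d_i}$. Apply Lemma 4.3, conditioned on the hash value of a given item. That item has a crowded endpoint with probability at most $2(I+1)2^{-Q}$. The expected number of relevant items at $u$ is at most $4mK^2+1$. ∎

Say that a run is *on track* at time $t$ if $|z_v^t/D-\theta_v^{g,t}|\le L^{-2}$ for all $v$.

**Claim 4.6.** Take a close history, and a run (ideal on $\hat s_g$, or pruned) that is on track at all times before $t$. For $z\le z_u^{t-1}+r_u$, every item counted by $N_k(z)$ at $u$ is relevant. If the run is pruned and $h_{t,k}$ is clean for $(u,t)$, then all relevant items at $u$ belong to $H_0$.

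*Proof.* The run's weights at time $t-1$, and all checkpoint weights, are within a factor 2 of the exact ones. Since $2^{r_u/D}\le2K$, a counted item is relevant. By (2), a relevant item satisfies
$$h_{t,k}(f)<4K^{d_i}x_e^{(i)}\le8K^{d_i}\hat x_e^{(i)}\le K^{2d_i}\hat x_e^{(i)},$$
so it passes every candidate test. Every $i$-candidate lies in envelope $i$. Hence an item with no crowded endpoint is never removed by a degree limit. ∎

Call $\sigma$ **accurate** for $g$ if, for every close history, both runs are on track at all times.

**Lemma 4.7.** A random $\sigma$ is accurate for $g$, except with probability $2^{-L}$.

*Proof.* Let $u$ be active in step $t$. Write $a_v=2^{\theta_v^{g,t-1}}$ and $\alpha=1/\sum_{v\in N(u)}a_v$. (An isolated vertex has all counts zero and takes the upper end of its interval.)

Call $h$ *good* for $(u,t)$ if it is clean and, among the items on edges $uv$,
$$\big|\{f:h(f)<\tfrac12 2^{-1/D}\alpha a_v\}\big|\ \le\ \frac m2\ <\ \big|\{f:h(f)<\tfrac12 2^{1/D}\alpha a_v\}\big|.$$
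These counts have means within 1 of $2^{\mp1/D}m/2$, and variances at most $m$. By Chebyshev's inequality, one of the two inequalities fails with probability at most $32D^2/m=32/L$. With Claim 4.5, at most a tenth of the hash seeds are not good.

Fix the blocks $\pi_t$ and apply Proposition 3.2 with a union bound. Except with probability $2^{-L}$, for every $(u,t)$ a majority of the $h_{t,k}$ are good. Assume this holds.

We show by induction that the error $\max_v|z_v^t/D-\theta_v^{g,t}|$ is at most $2(t+1)/D$, which is below $L^{-2}$. This holds at $t=0$. Let $\gamma$ be the error before step $t$.

By Claim 4.6, pruning does not change $N_k$ on the allowed interval when $h_{t,k}$ is good. So, within that interval, $z$ is accepted if $z/D\le\log\alpha-\gamma-1/D$, and rejected if $z/D\ge\log\alpha+\gamma+1/D$.

By Lemma 4.1, the exact value $\theta_u^{g,t}$ is $\log\alpha$ clipped to
$$[\theta_u^{g,t-1}-3\log K,\ \ \theta_u^{g,t-1}+\log\rho_u].$$
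The function $\log\rho$ is $(3\log K)$-Lipschitz. So the run's interval, divided by $D$, has endpoints within $\gamma+2/D$ of these. Clipping is 1-Lipschitz in its three arguments, and hence the new error is at most $\gamma+2/D$. ∎

**Corollary 4.8.** The reference states form an orbit.

*Proof.* Use induction on $g$. With an accurate seed, the ideal run on $s_g$ estimates each $1/\phi\le K^2$ within $3K^2L^{-2}+1/D$. Both coordinates of its output are then within $L^{-2}$ of $F(s_g)$. The other seeds shift the expectation by at most $2L\cdot2^{-L}$. ∎

Accuracy alone is too weak to reuse the seeds across epochs. The next two lemmas show that, at a given vertex, a pruned run almost always agrees *exactly* with the ideal run on the reference state.

**Lemma 4.9.** Fix $g$ and $u$. Except with probability $2^{-Q/2}$ over $\sigma$, the following holds for every close history: the pruned run and the ideal run on $\hat s_g$ give $u$ the same values $z_u^0,\ldots,z_u^\tau$.

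*Proof.* Draw an arc from $(v,t)$ to $(v,t-1)$. If $v$ is active in step $t$, also draw an arc to $(v',t-1)$ whenever an item on $vv'$ is relevant for some $h_{t,k}$. Call $(v,t)$ *dirty* if $v$ is active and some $h_{t,k}$ is not clean for $(v,t)$.

Suppose $\sigma$ is accurate and no pair reachable from $(u,\tau)$ is dirty. By Claim 4.6 and induction on $t$, the two runs agree at every reachable pair, as required.

If a reachable pair is dirty, take one with the largest $t$, and a path to it. The earlier pairs on the path are not dirty. Relevant items lie in envelope 0, so each earlier active pair has at most $L^{30}$ relevant items for each $k$. The path therefore has a *label* that records, for each step, either "stay" or a value of $k$ and a rank at most $L^{30}$. The number of labels is at most
$$\tau(1+RL^{30})^\tau=2^{O(L^{0.97})}.$$

Fix a label and the strings $\omega_k$. A non-uniform program can follow the label while reading $\pi_\tau,\pi_{\tau-1},\ldots$ once, remembering only the current vertex. It then uses the next block to test whether the final pair is dirty.

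With truly random blocks, the program accepts with probability at most $RL^{10}2^{-Q}$, by Claim 4.5. Proposition 3.3 adds at most $2^{-Q}$. A union bound over the labels, together with Lemma 4.7, completes the proof. ∎

**Lemma 4.10.** Fix $g$, $u$, and $\delta\in[2^{-L},L^{-6}]$. Except with probability $L^{11}\delta$ over $\sigma$, the ideal runs on all states within distance $\delta$ of $s_g$ give $u$ the same values $z_u^0,\ldots,z_u^\tau$.

*Proof.* Fix the hash functions. The update of a vertex $v$ is nondecreasing in $z_v^{t-1}$ and $r_v$, and nonincreasing in the values of its neighbors. So raising the inputs $z^0,r$ on the left, and lowering them on the right, raises all left values and lowers all right values.

Consider the run on $s_g$ as a function of a real parameter $\xi\in[-1,2]$. Each $z_u^t$ is monotone in $\xi$, integer-valued, and within $DL$ of $D\theta_u$. Over all $t$, there are at most $2L^6$ points at which one of these functions jumps.

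Let $\eta=3\delta D\log K$, and take any state within $\delta$ of $s_g$. Its rounded inputs at $\xi$ lie between those of $s_g$ at $\xi-\eta$ and at $\xi+\eta$, in the order just described. By monotonicity, so do the values of $u$. They are therefore determined, unless $[\xi-\eta,\xi+\eta]$ contains a jump. That has probability at most $2L^6(2\eta+2^{-L})\le L^{11}\delta$. ∎

**Lemma 4.11.** For some master seed, the history $\hat s_0,\ldots,\hat s_J$ is close.

*Proof.* Let $\delta_g=L^{13g}\delta_0$. Since $J\log L=o(\sqrt L)$, we have $\delta_J\le L^{-6}$.

Call $\sigma$ *irregular* for $(g,u)$ if the conclusion of Lemma 4.9, or that of Lemma 4.10 with $\delta=\delta_g$, fails. This has probability at most $2L^{11}\delta_g$.

For each $(g,u)$, consider three functions of $\sigma$: the indicator of irregularity, and the two coordinates of the change that the ideal run on $s_g$ makes at $u$. They are bounded by $L$ and do not depend on the master seed. Call a group *representative* if its three averages are within $L\delta_0$ of their expectations. By Chebyshev's inequality, this fails with probability at most $3\delta_0$. By Proposition 3.2 and a union bound, some master seed has a majority of representative groups for every $(g,u)$. Fix such a seed.

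We prove $\|\hat s_g-s_g\|\le\delta_g$ by induction. Compare the output at $u$ of the pruned run with that of the ideal run on $s_g$. For a regular seed, the values $z_u^t$ coincide, so the outputs differ by at most $\delta_g$. For an irregular seed, they differ by at most $3L$. The average of a representative group is therefore within
$$\delta_g+3L\,(2L^{11}\delta_g+L\delta_0)+L\delta_0\le\delta_{g+1}$$
of $s_{g+1}(u)$. The same holds for the median. ∎

### 4.5 The Final Algorithm: Concluding the Proof of Theorem 1

Take the master seed from Lemma 4.11. By Lemma 4.7, some run seed is accurate for all $g<J$. Its pruned runs give numbers $2^{\lfloor(z_u^t+z_v^t)/D\rfloor}$ that lie between $x_{uv}^{g,t}/4$ and $2x_{uv}^{g,t}$.

For an edge $e$ of $G$, sum these numbers over $g$, $t$, and the two copies of $e$. Divide by $36T$, and call the result $y_e$. It has $O(L)$ bits, and it is computable in logspace by Lemma 4.4.

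By Lemma 4.2, $y$ is a fractional matching, and the vertices of load at least $1/1440$ form a vertex cover $U$. Thus $|U|\le2880|y|$.

Sample the edges pairwise independently, each with a power-of-two probability in $(y_e/8,y_e/4]$. Keep the sampled edges that touch no other sampled edge. A sampled edge is kept with probability at least $1/2$. So some $O(L)$-bit sampling seed gives a matching of size at least $|y|/16$.

The algorithm enumerates all master seeds, run seeds, and sampling seeds. It discards the choices for which $y$ is not a fractional matching or $U$ is not a cover. It outputs the largest matching and the smallest cover found. This proves Theorem 1 with $c=46080$. ∎

## 5 Boosting the Approximation Ratio

We now derive Results 1 and 2. The arguments adapt known reductions, and we check that they run in logspace. Throughout, $\varepsilon$ is a small constant with $1/\varepsilon$ a power of two. We rescale it at the end.

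### 5.1 A Bounded-Degree Subgraph

The next lemma uses the edge-degree constraints of Bernstein and Stein [BS15].

**Lemma 5.1.** In logspace, one can compute a subgraph of $G$ of degree $O_\varepsilon(1)$, a fractional matching $x$ supported on it, and a fractional vertex cover $y$ of $G$, such that
$$|y|\le(1+\varepsilon)|x|+\varepsilon\mu(G).$$

*Proof.* Let $q$ be a large constant and $\beta=q^2$. Maintain a multiset $H$ of edges, initially empty, with degrees $d_v$. An edge $uv$ of $G$ is *underfull* if $d_u+d_v\le\beta-1$. An edge of $H$ is *overfull* if $d_u+d_v\ge\beta+2$.

In one iteration, apply Theorem 1 separately to the underfull and the overfull edges, and take the larger of the two matchings. Add one copy of each of its edges if they are underfull, and remove one copy otherwise. Degrees never exceed $\beta$.

Each changed edge raises $(2\beta+1)|H|-\sum_vd_v^2$ by at least 1. This quantity starts at 0 and is at most $6\beta^2\mu(G)$, because $|H|\le2\beta\mu(G)$.

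Run a large constant number of iterations, and take $H$ at the start of the iteration with the fewest changes. The union $X$ of that iteration's two covers has size at most $\varepsilon\mu(G)/9$. It covers all underfull and overfull edges.

Let $\zeta(d)$ be $(d-\beta/2+q)/(2q)$, clipped to $[0,1]$. Set $y_v=1$ on $X$, and $y_v=\zeta(d_v)$ elsewhere. Since $\zeta(d)+\zeta(\beta-d)=1$, this is a fractional cover. Let each copy of $uv$ in $H$ contribute $1/\max\{d_u,d_v\}$ to $x_{uv}$. This gives a fractional matching. Now
$$\sum_v\zeta(d_v)=\sum_{uv\in H}\Big(\frac{\zeta(d_u)}{d_u}+\frac{\zeta(d_v)}{d_v}\Big).$$
Each term is at most $8/\beta$, so the copies that touch $X$ contribute at most $8|X|$.

For any other copy, assume $d_u\ge d_v$, and recall that $d_u+d_v\le\beta+1$. If $\zeta(d_v)=0$, the term is at most $1/d_u$. Otherwise both degrees are within $q+1$ of $\beta/2$, and $\zeta(d_u)+\zeta(d_v)\le1+1/(2q)$. The term is then at most $(1+O(1/q))/d_u$. Hence $|y|\le(1+O(1/q))|x|+9|X|$. ∎

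### 5.2 Vertex Cover: Proof of Result 2

In an unweighted graph, $\{v:y_v\ge1/2\}$ is a cover of size at most $2|y|$. This is at most $2+4\varepsilon$ times the optimum.

For weights $w_v$, try every $j$ up to the bit length of the total weight. One choice satisfies $\mathrm{OPT}\le2^j<2\,\mathrm{OPT}$. Set
$$w'_v=\min\big\{\lceil w_vn/(\varepsilon2^j)\rceil,\ 10n/\varepsilon\big\}.$$
Replace each vertex $v$ by $w'_v$ twins, cover the resulting unweighted graph, and select $v$ if all its twins are in the cover. The selected vertices cover $G$.

For the right $j$, the new optimum is at most $\mathrm{OPT}\cdot n/(\varepsilon2^j)+n\le2n/\varepsilon$. So no vertex with $w'_v=10n/\varepsilon$ is selected, and the selected weight is at most $(2+4\varepsilon)(1+2\varepsilon)\mathrm{OPT}$. Output the lightest cover over all $j$. ∎

### 5.3 Matching: Proof of Result 1

We use two published results.

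**Proposition 5.2** ([KLST01]). Let a bipartite graph have weights in $\{1,\ldots,W\}$. Its *unfolding* has copies $v^1,\ldots,v^W$ of each vertex, and edges $u^iv^{w(uv)+1-i}$ for $1\le i\le w(uv)$. The maximum matching size of the unfolding equals the maximum matching weight of the graph.

**Proposition 5.3** ([BRS20]). A maximal independent set in a graph of constant maximum degree is computable in logspace.

**Bipartite graphs with bounded weights.** Let $W$ be a constant. On a bipartite graph, the subgraph from Lemma 5.1 has a matching of size at least $|x|\ge(1-2\varepsilon)\mu$.

Apply this to the unfolding, and keep the original edges that have a copy in the subgraph, as in [BDL21]. The kept edges have bounded degree, and their unfolding contains the subgraph. By Proposition 5.2, they contain a matching of weight at least $1-2\varepsilon$ times the optimum. We call the kept edges a *sparsifier*.

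**General graphs with bounded weights.** We use short augmentations [PS04] and random bipartitions [LPP15]. An *augmentation* of a matching $M$ is an alternating path or cycle $P$ such that $M\oplus P$ is a heavier matching.

**Claim 5.4.** Suppose $M^*$ is a matching with $w(M^*)\ge w(M)+\gamma\,\mathrm{OPT}$, and let $k=\lceil2W/\gamma\rceil$. Then $M\cup M^*$ contains vertex-disjoint augmentations, each with at most $4k$ edges, whose total gain is at least $\gamma\,\mathrm{OPT}/2$.

*Proof.* Delete from $M^*$ every $k$-th of its edges along each component of $M\oplus M^*$. This loses weight at most $W|M^*|/k\le\gamma\,\mathrm{OPT}/2$. The components of the new symmetric difference have at most $4k$ edges. Take those with positive gain. ∎

Suppose $w(M)\le(1-\varepsilon)\mathrm{OPT}$, and apply the claim with $\gamma=\varepsilon$. Two-color the vertices $(4k+1)$-wise independently, using an $O(\log n)$-bit seed. Let $G'$ consist of the bichromatic edges that avoid the endpoints of monochromatic edges of $M$.

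A properly colored augmentation lies in $G'$, and each augmentation is properly colored with probability at least $2^{-4k}$. So for some coloring, $G'$ has a matching heavier than $M\cap G'$ by $\gamma'\,\mathrm{OPT}$, where $\gamma'=\varepsilon2^{-4k-1}$.

Compute a sparsifier $H$ of $G'$ that loses at most a $\gamma'/2$ fraction of its optimum. Then $H\cup M$ has bounded degree, and contains a matching of weight at least $w(M)+\gamma'\,\mathrm{OPT}/2$. By Claim 5.4, it contains $\Omega(\mathrm{OPT})$ disjoint augmentations whose length is at most a constant $k'$.

The intersection graph of all augmentations of length at most $k'$ in $H\cup M$ has bounded degree. Proposition 5.3 finds a maximal disjoint family of them. Each member meets at most $k'+1$ of the disjoint augmentations above, so the family has $\Omega(\mathrm{OPT})$ members. Each member gains at least 1.

Trying all colorings and keeping the best result thus gains $\Omega_{\varepsilon,W}(\mathrm{OPT})$. Starting from the empty matching, constantly many repetitions give a $(1-\varepsilon)$-approximation.

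**Arbitrary weights.** We follow [GP13]. Give each edge the *scale* $\lfloor\log_{1/\varepsilon}w(e)\rfloor$, and delete the scales in one residue class modulo $1/\varepsilon$. We try all classes. One of them loses at most $\varepsilon\,\mathrm{OPT}$.

The remaining scales form bands of consecutive values. In a band with lowest scale $i$, replace $w$ by $\lfloor w\varepsilon^{i-1}\rfloor$. This loses a factor of at most $1-\varepsilon$ and gives weights at most $(1/\varepsilon)^{1/\varepsilon}$. Compute a $(1-\varepsilon)$-approximate matching in each band independently. Their total weight is at least $(1-3\varepsilon)\mathrm{OPT}$.

Keep an edge of these matchings unless it touches an edge of the matching of a higher band. The kept edges form a matching. An edge $e$ touches at most two matched edges of the $p$-th band below its own, and each has weight at most $\varepsilon^pw(e)$. So we discard at most a $4\varepsilon$ fraction of the total weight. The best residue class gives a $(1-7\varepsilon)$-approximation. ∎
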